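\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bA}{\mathbf A}
\newcommand{\bU}{\mathbf U}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Wb}{\overline W}
\newcommand{\Sb}{\overline S}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
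\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title{Groups of self homotopy equivalences of simply connected finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a group is the group $\E(X)$ of homotopy classes of self equivalences of a simply connected finite complex if and only if it is isomorphic to a congruence subgroup of a linear algebraic group over $\Q$. Self equivalences relative to a connected subcomplex give the same class of groups. For every algebraic subgroup $\bG\subset\GL_n$ we construct a finite complex $X$ of dimension $32$ such that
$$
\E(X_R)\cong\bG(R)\quad\text{for every subring } R\subset\Q.
$$
This solves Kahn's realizability problem for simply connected finite complexes. The answer is strictly smaller than the class of arithmetic groups: the free group of rank two occurs, but infinitely many finitely generated free groups do not.
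\end{abstract}

\section*{Introduction}

Let $X$ be a simply connected finite complex and let $A\subset X$ be a connected subcomplex. The spaces $B\aut(X)$ and $B\aut^A(X)$ classify fibrations with fibre $X$ and with fibre the pair $(X,A)$, trivialized along $A$. The holonomy of such fibrations takes values in the groups
$$
\E(X)=\pi_0\aut(X)\quad\text{and}\quad \E^A(X)=\pi_0\aut^A(X).
$$
F\'elix, Fuentes and Murillo \cite{ffm1,ffm2} give Lie models for these classifying spaces once the holonomy is restricted to a subgroup acting nilpotently on homology. As an application they compute $\E^{A_\Q}(X_\Q)$ when $X$ is obtained from $A$ by attaching a cell. In that theory the group is part of the input. The question that comes before it, which groups arise at all, is Kahn's realizability problem \cite{kahn,ark}. We answer it for simply connected finite complexes.

The known restrictions come from Sullivan \cite{sul2} and Wilkerson \cite{wil}: $\E(X_\Q)$ is the group of rational points of a linear algebraic group, and $\E(X)\to\E(X_\Q)$ has finite kernel and arithmetic image. Serre \cite{ser3} noted that $\E(X)$ is also residually finite; see \cite{mez,gol} for details. For the relative groups, see Espic and Saleh \cite{es} and Kupers \cite{kup}.

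In the other direction, Sullivan observed that every commensurability class of arithmetic groups is attained \cite[\S10]{sul2}. Exact realizations are harder. Oka \cite{oka} obtained families of finite cyclic groups. Costoya and Viruel realized all finite groups by rational spaces \cite{cv1}, and then certain orthogonal groups of families of forms \cite{cv2}. In the latter paper they raise the case of general linear algebraic groups, and realize most adjoint simple groups up to finite index. Bai, Liu and Yang \cite{bly}, correcting work of Benkhalifa \cite{ben}, realize every group by a localized complex, which need not be of finite type.

For an algebraic subgroup $\bG\subset\GL_n$ defined over $\Q$, not necessarily connected, and a subring $R\subset\Q$, put $\bG(R)=\bG(\Q)\cap\GL_n(R)$. Let $\bG[m]$ be the kernel of $\bG(\Z)\to\GL_n(\Z/m)$. A {\em congruence subgroup} of $\bG$ is a subgroup of $\bG(\Q)$ which contains some $\bG[m]$ with finite index. Our main result is:

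\begin{theorem}\label{prin1}
For a group $\Gamma$ the following are equivalent.
\begin{enumerate}[{\rm (i)}]
\item $\Gamma\cong\E(X)$ for a simply connected finite complex $X$.
\item $\Gamma\cong\E^A(X)$ for a simply connected finite complex $X$ and a connected subcomplex $A$.
\item $\Gamma$ is isomorphic to a congruence subgroup of a linear algebraic group over $\Q$.
\item $\Gamma\cong\bG(\Z)$ for some $n$ and some algebraic subgroup $\bG\subset\GL_n$ defined over $\Q$.
\end{enumerate}
\end{theorem}

In other words, the groups $\E(X)$ are exactly the groups of invertible integer matrices that can be defined by polynomial equations. They include $\Z$, all finitely generated nilpotent groups, $\SL_n(\Z)$ and $\mathrm{Sp}_{2g}(\Z)$. The realization holds in a fixed dimension and for all localizations at once, see Theorem \ref{real}:

\begin{theorem}\label{prin2}
For every algebraic subgroup $\bG\subset\GL_n$ defined over $\Q$ there is a simply connected finite complex $X$ of dimension $32$, with cells in even dimensions only, such that
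$$
\E(X_R)\cong\bG(R)
$$
for every subring $R\subset\Q$, compatibly with localization.
\end{theorem}

In particular, the groups $\E(X_\Q)$ are exactly the groups of rational points of linear algebraic groups. The congruence condition in Theorem \ref{prin1} is a restriction that arithmeticity does not detect. Every finitely generated nonabelian free group has finite index in $\SL_2(\Z)$, and yet, see Theorem \ref{free}:

\begin{theorem}\label{prin3}
The free group of rank $k$ is the group of self homotopy equivalences of a simply connected finite complex for infinitely many $k$, including $k=2$. For infinitely many other $k$ it is not.
\end{theorem}

Rational models alone cannot give these results. They do not see the kernel of $\E(X)\to\E(X_\Q)$, and passing from a Postnikov piece to one of its skeleta usually creates new self equivalences. We construct instead an integral Postnikov piece $P$ with four nonzero homotopy groups, in degrees $2,29,30,31$, and with three properties. Its first $k$-invariant records a form $h$ on $\pi_2P$ whose stabilizer, up to scalars, is $\bG$. Its last $k$-invariant is a sum of two classes of different weights, and this removes the scalars. Finally, the Steenrod operations act so freely on $h$ that $P$ needs no cell of dimension $33$, and therefore $P$ and its $32$-skeleton have the same self equivalences.

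Placing forms in a $k$-invariant is the method of \cite{cv2}, and mixing weights is the mechanism of the rigid Sullivan algebras of Arkowitz and Lupton \cite{al}. Our description of $\bG$ by tensors rests on Chevalley's theorem; compare \cite{gp}. For the congruence property we follow Wilkerson \cite{wil} in using nilpotent simplicial groups and minimal models.

Section 1 collects the tools. In \S2 we prove that (ii) implies (iv) in Theorem \ref{prin1}. The form $h$ is built in \S3. In \S4 we prove Theorem \ref{prin2} and complete the proof of Theorem \ref{prin1}. Section 5 contains examples and the proof of Theorem \ref{prin3}.

\section{Preliminaries}

Algebraic groups are linear and defined over $\Q$. A lattice is a finitely generated free abelian group, and $R$ always denotes a subring of $\Q$. The $R$-localization of a space $X$ is $X_R$, and $X[m]$ is its $m$-th Postnikov section. We write $[X,Y]^A$ for homotopy classes relative to $A$ of maps extending a given map on $A$. Connected subcomplexes are nonempty. Signs written $\pm$ depend only on degrees and play no role.

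\subsection{Congruence groups}

Give $\Q$ the ring topology in which the subgroups $m\Z$, $m\ge1$, are a basis of neighbourhoods of $0$. The rational points of an affine $\Q$-variety inherit the {\em congruence topology}, and morphisms of varieties are continuous. In $\bG(\Q)$ the subgroups $\bG[m]$ are a basis of neighbourhoods of $1$. Hence congruence subgroups do not depend on the embedding of $\bG$, and their preimages under morphisms of algebraic groups are open.

\begin{lemma}\label{cong}
Let $\bG\subset\GL_n$ and let $\rho\colon\Gamma\to\bG(\Q)$ be a homomorphism whose image consists of matrices with bounded denominators. Suppose that $\Gamma$ has a normal subgroup $\Gamma'$ of finite index such that $\rho|_{\Gamma'}$ is injective and $\rho(\Gamma')$ is open. Then $\Gamma\cong\bH(\Z)$ for some algebraic subgroup $\bH$ of some $\GL_{n'}$. In particular this holds for every congruence subgroup.
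\end{lemma}

\begin{proof}
The group $\rho(\Gamma)$ preserves the lattice $\sum_\gamma\rho(\gamma)\Z^n$, so we may assume $\rho(\Gamma)\subset\bG(\Z)$. Choose $m$ with $\bG[m]\subset\rho(\Gamma')$ and replace $\Gamma'$ by $\Gamma'\cap\rho^{-1}\bG[m]$. Then $\rho$ maps $\Gamma'$ isomorphically onto $\bG[m]$. The finite group $\Theta=\Gamma/\Gamma'$ acts on $(\Z/m)^n$, and $\Gamma$ is identified with the group of pairs $(g,\theta)\in\bG(\Z)\times\Theta$ such that $g$ and $\theta$ act in the same way on $(\Z/m)^n$.

Choose an equivariant surjection $\varepsilon\colon\Z[\Theta]^n\to(\Z/m)^n$. The algebraic group $\bH=\bG\times\Theta$ acts faithfully on $\Q^n\oplus\Q[\Theta]^n$. The stabilizer in $\bH(\Q)$ of the lattice
$$
\{(v,u)\in\Z^n\oplus\Z[\Theta]^n\ :\ v\equiv\varepsilon(u)\bmod m\}
$$
is exactly the above group of pairs.
\end{proof}

We use the following facts on a finitely generated nilpotent group $N$, see \cite{seg}. The subgroup $N^m$ generated by the $m$-th powers has finite index. Every subgroup of $N$ is closed in the profinite topology and has finite index in its isolator. Rationalization and profinite completion are exact on such groups. If $N$ is torsion free, with Malcev Lie algebra $\fn$, then $\log N$ contains a lattice of full rank in $\fn$ and is contained in another.

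\subsection{Relative homotopy classes}

\begin{lemma}\label{hasse}
Let $(X,A)$ be a pair of connected finite complexes. Let $Y$ be simply connected with finitely generated homotopy groups, and let $\widehat Y$ be its profinite completion. Then $[X,Y]^A\to[X,Y_\Q]^A$ is finite-to-one and $[X,Y]^A\to[X,\widehat Y]^A$ is injective.
\end{lemma}

\begin{proof}
When $A$ is a point these statements are \cite[Corollary II.5.4]{hmr} and \cite[Theorem 3.2]{sul1}. In general, use the fibration $\map^*(X,Y)\to\map^*(A,Y)$. The relative classes lying over the pointed class of a map $f$ correspond to the cosets of $K_1$ in $K_2$, where $K_2=\pi_1(\map^*(A,Y),f|_A)$ and $K_1$ is the image of $\pi_1(\map^*(X,Y),f)$. These groups are finitely generated and nilpotent. Replacing $Y$ by $Y_\Q$ or by $\widehat Y$ rationalizes or completes them \cite[V.5.1, VI.7.1]{bk}. The elements of $K_2$ that map into $(K_1)_\Q$ form the isolator of $K_1$, and those that map into $\widehat K_1$ form its profinite closure. The lemma follows from the facts recalled above.
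\end{proof}

\subsection{Principal fibrations and Whitehead products}\label{principal}

Let $Y'\to Y''$ be the principal fibration induced by $\kappa\colon Y''\to K(C,m+1)$. The fibre $K(C,m)$ acts on $Y'$, so $H^m(Z;C)$ acts on $[Z,Y']$ for any complex $Z$. We write this action as $\phi\cdot f$. By the homotopy sequence of mapping spaces, its orbits are the fibres of $[Z,Y']\to[Z,Y'']$, and the stabilizer of $f$ is the image of
$$
\kappa_*\colon\pi_1\bigl(\map(Z,Y''),\bar f\bigr)\longrightarrow\pi_1\bigl(\map(Z,K(C,m+1)),\kappa\bar f\bigr)=H^m(Z;C),
$$
where $\bar f$ is the projection of $f$. The next lemma is classical, see \cite{mey}.

\begin{lemma}\label{cross}
Let $Y$ be a simply connected space whose homotopy groups $\pi_i$ are finitely generated free $R$-modules, and let $m\ge3$. Let $\mu\colon K(\pi_m,m)\times Y[m]\to Y[m]$ be the action and let $\kappa\in H^{m+2}(Y[m];\pi_{m+1})$ be the $k$-invariant. Then $\mu^*\kappa=1\times\kappa+b$, where
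$$
b\in H^m(K(\pi_m,m);R)\otimes H^2(Y[m];R)\otimes\pi_{m+1}=\Hom(\pi_m\otimes\pi_2,\pi_{m+1})
$$
is, up to sign, the Whitehead product.
\end{lemma}

\begin{proof}
The cohomology of $K(\pi_m,m)$ with coefficients in $R$ vanishes in degrees $m+1$ and $m+2$, so $\mu^*\kappa$ has the stated form. For $\alpha\in\pi_m$ and $x\in\pi_2$, the value $b(\alpha\otimes x)$ is the obstruction to lifting $\mu(\alpha\times x)\colon S^m\times S^2\to Y[m]$ to $Y[m+1]$. This is the class in $\pi_{m+1}$ of the attaching map of the top cell, which is $\pm[\alpha,x]$.
\end{proof}

We also need the corresponding description of a Serre differential. Let $F\to Y\to K(\Pi,2)$ be a fibration with $2$-connected fibre, where $\Pi$ is a finitely generated free $R$-module. Each $x\in\pi_2Y=\Pi$ gives a fibration over $S^2$ with a section, and so a clutching map $c_x\colon S^1\times F\to F$ preserving the base point of $F$. For $\alpha\colon S^j\to F$, the maps $(\theta,u)\mapsto c_x(\theta,\alpha(u))$ and $(\theta,u)\mapsto\alpha(u)$ agree on $S^1\vee S^j$, and their difference class is $\pm[x,\alpha]$. On the other hand, the differential $d_2\colon H^{j+1}(F)\to\Pi^*\otimes H^j(F)$, evaluated at $x$, is the Wang homomorphism $a\mapsto\pm c_x^*(a)/[S^1]$. Consequently
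\begin{equation}\label{wang}
\langle d_2a,x\otimes\alpha\rangle=\pm\langle a,[x,\alpha]\rangle\quad\text{and}\quad d_2(\theta a)=(1\otimes\theta)\,d_2a,
\end{equation}
the latter with mod $p$ coefficients, for $\theta$ a Steenrod square or a reduced power.

\section{The congruence property of relative self equivalences}

Fix a simply connected finite complex $X$ and a connected subcomplex $A$. Put $\Gamma=\E^A(X)$, the group of units of the monoid $[X,X]^A$.

\begin{theorem}\label{nec}
There is an algebraic subgroup $\bH$ of some $\GL_n$ with $\Gamma\cong\bH(\Z)$.
\end{theorem}

We will verify the hypotheses of Lemma \ref{cong}. Take $(X,A)$ to be a pair of finite reduced simplicial sets. Let $GX$ be the Kan loop group and let $\Wb$ be the right adjoint of $G$. The simplicial group $GX$ is free on finitely many nondegenerate generators and their degeneracies, and these include the generators of $GA$. For any simplicial group $N'$ under $GA$ we have
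\begin{equation}\label{adj}
[GX,N']^{GA}=[X,\Wb N']^A.
\end{equation}
A homotopy of morphisms of simplicial groups or Lie algebras is a family of morphisms $\eta_u$ in degree $k$, indexed by $u\in\Delta^1_k$ and compatible with faces and degeneracies. In this section all morphisms and homotopies are relative to $A$.

By Curtis' theorem \cite{cur}, the connectivity of the terms of the lower central series of $GX$ tends to infinity. So we may choose $c$ such that, if $N$ is the largest quotient of $GX$ which is nilpotent of class $c$, the map $X\to\Wb N$ is $(\dim X+2)$-connected. By (\ref{adj}), $[X,X]^A$ is then the monoid of homotopy classes of endomorphisms of $N$.

Let $\fn$ be the degreewise Malcev Lie algebra of $N$, so that $N\subset\exp\fn$, and let $\fa\subset\fn$ be the part coming from $GA$. We work in the category of simplicial Lie algebras over $\Q$ which are nilpotent of class at most $c$, with the model structure of \cite[II.4]{qui}. In it $\fa\to\fn$ is a free map. The Dold--Kan correspondence gives a splitting of simplicial vector spaces
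$$
\fn/([\fn,\fn]+\fa)=\cH\oplus C,
$$
where $C$ is acyclic and the normalized complex of $\cH$ has zero differential. That complex is $H_{j+1}(X,A;\Q)$ in degree $j$. Since $C$ is projective, we may lift it to a simplicial subspace of $\fn$. Let $r\colon\fn\to\fm$ be the quotient by the ideal generated by $C$.

\begin{lemma}\label{minimal}
The map $\fa\to\fm$ is free, and $r$ has a section $s$ with $sr\simeq\id$. The map $s$ identifies $\fn$ with the coproduct of $\fm$ and the free object on $C$. Every self homotopy equivalence of $\fm$ is an automorphism.
\end{lemma}

\begin{proof}
In a free nilpotent Lie algebra, any lift of a basis of the abelianization is a free generating set. So $\fm$ is degreewise free, with abelianization $\fn^{ab}/C$. Lift a basis of the normalized complex of $\cH$ to $\fm$. These lifts and their degeneracies generate $\fm$ freely over $\fa$.

The graded pieces of the lower central series of $\fn$ and $\fm$ are the free Lie powers of their abelianizations. Since $\fn^{ab}\to\fn^{ab}/C$ is a simplicial homotopy equivalence, $r$ is a weak equivalence. It is also surjective, so the lifting property gives $s$ and a homotopy $sr\simeq\id$. The map from the coproduct to $\fn$ is an isomorphism on abelianizations, hence an isomorphism.

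A self homotopy equivalence of $\fm$ is an isomorphism on $\cH$, because the differential is zero, and it is the identity on $\fa$. It is therefore an isomorphism on $\fm^{ab}$, and so on $\fm$.
\end{proof}

As $\fm$ has finitely many nondegenerate generators, its automorphisms are the rational points of an algebraic group $\bA$ acting algebraically on each $\fm_k$. We take $\bA$ to be the Zariski closure of $\bA(\Q)$. For $\alpha\in\bA(\Q)$ let $\tilde\alpha$ be the automorphism of $\fn$ which is $\alpha$ on $\fm$ and the identity on $C$. It depends algebraically on $\alpha$, and $r\tilde\alpha s=\alpha$.

\begin{lemma}\label{unip}
The automorphisms of $\fm$ homotopic to the identity are the rational points of a normal unipotent subgroup $\bU\subset\bA$.
\end{lemma}

\begin{proof}
They form a normal subgroup $U$ of $\bA(\Q)$. It acts trivially on $\cH$, so it lies in the unipotent group $\ker(\bA\to\GL(\cH))$. By the Malcev correspondence it suffices to show that $U$ is closed under rational powers.

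Let $\eta$ be a homotopy from $\id$ to $\alpha$. Write $\cH=\bigoplus_j\cH(j)$, where the normalized complex of $\cH(j)$ is concentrated in degree $j$. The difference between $\eta$ and the constant homotopy has components
$$
\cH(j)\otimes\bigl(\Q[\Delta^1]/\Q[\{0\}]\bigr)\longrightarrow\cH(j').
$$
The source is acyclic and vanishes in degrees below $j$, so this component is zero for $j'\le j$. Thus each $\eta_u$ is unipotent on $\cH_k$. As it fixes $\fa_k$, it is a unipotent automorphism of $\fm_k$. For $\nu\in\Q$, the automorphisms $\exp(\nu\log\eta_u)$ are again compatible with faces and degeneracies. They form a homotopy from $\id$ to $\alpha^\nu$.
\end{proof}

Put $\bG=\bA/\bU$. A torsor under a unipotent group over an affine $\Q$-variety is trivial, so $\bA\to\bG$ has a section $\sigma$ as a morphism of varieties, with $\sigma(1)=1$. In particular $\bG(\Q)=\bA(\Q)/\bU(\Q)$, and by Lemma \ref{minimal} this is the group of homotopy classes of self equivalences of $\fn$. We obtain a homomorphism
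$$
\rho\colon\Gamma\longrightarrow\bG(\Q),\qquad\rho[f]=[rf_\Q s],
$$
where $f$ is an endomorphism of $N$ and $f_\Q$ is the induced endomorphism of $\fn$.

Endomorphisms of $N$, and homotopies between them, descend to the degreewise finite simplicial group $N/N^m$. Let $\Gamma_m$ be the group of classes $[f]\in\Gamma$ which become homotopic to the identity on $N/N^m$. It is the kernel of a homomorphism to a finite monoid, so it is normal and of finite index.

\begin{lemma}\label{open}
The image of $\rho$ has bounded denominators in any faithful representation of $\bG$, and every $\rho(\Gamma_m)$ is open.
\end{lemma}

\begin{proof}
Let $[f]\in\Gamma$. The map $f_\Q$ preserves the lattice spanned by $\log N_k$. So the matrix of $\alpha=rf_\Q s$ on $\fm_k$ has denominators bounded independently of $f$. Its determinant is a product of powers of the determinants of $f$ on the spaces $H_j(X,A;\Q)$, hence is $\pm1$. Every regular function on $\bA$ is a polynomial in finitely many of these matrix entries and inverse determinants. This proves the first assertion.

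For the second, let $x\in N_k$ be one of the finitely many nondegenerate generators. The two morphisms
$$
\bG\longrightarrow\fn_k,\qquad g\longmapsto\log\bigl(x^{-1}\,\widetilde{\sigma(g)}^{\,\pm1}(x)\bigr),
$$
send $1$ to $0$, and $\log N_k^m$ is a neighbourhood of $0$. Hence, for all $g\in\bG(\Q)$ close enough to $1$, the automorphism $\widetilde{\sigma(g)}$ preserves $N$ and induces the identity on $N/N^m$. It defines an element of $\Gamma_m$ whose image is $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nec}]
Let $\widehat N=\varprojlim N/N^m$. The space $Y=\Wb N$ is simply connected with finitely generated homotopy groups. These are computed from the Moore complex of $N$ by taking kernels and quotients of finitely generated nilpotent groups. By exactness, $\Wb\exp\fn$ is $Y_\Q$ and $\Wb\widehat N$ is $\widehat Y$.

By (\ref{adj}), all elements of $\ker\rho$ have the same image in $[X,Y_\Q]^A$. So $\ker\rho$ is finite by Lemma \ref{hasse}.

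Now let $[f]$ belong to every $\Gamma_m$. For each $m$, the homotopies between the two morphisms $GX\to N/N^m$ given by $f$ and $\id$ form a nonempty finite set. The inverse limit of these sets is nonempty, so $f$ and $\id$ have the same image in $[X,\widehat Y]^A$. By Lemma \ref{hasse}, $[f]=1$.

It follows that some $\Gamma_m$ meets $\ker\rho$ trivially. Lemma \ref{open} now shows that Lemma \ref{cong} applies with $\Gamma'=\Gamma_m$.
\end{proof}

\section{Algebraic groups as stabilizers of a form}

In this section and the next, $\bG\subset\GL_n$ is a fixed algebraic subgroup. For a lattice $\Pi$ we put $\Pi_R=\Pi\otimes R$, and we let $S=\bigoplus S_i$ be the symmetric algebra on its dual, graded by polynomial degree. As $S=H^*(K(\Pi,2);\Z)$, the Steenrod operations act on $S/p$. On a linear form $v$ the total square is $v+v^2$, and the total reduced power at $3$ is $v+v^3$.

\begin{proposition}\label{form}
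There are a lattice $\Pi=\Z^{k+1}\oplus E$ with $k\ge3$, a faithful representation of $\bG$ on $E_\Q$, extended trivially to the first summand, and a $\bG$-invariant form $h\in S_{14}$ with the following properties. We write $t_0,\dots,t_k$ for the coordinates of the first summand.
\begin{enumerate}[{\rm (a)}]
\item For every $R$, the automorphisms $\gamma$ of $\Pi_R$ with $h\circ\gamma\in\Q h$ are exactly the $\lambda g$ with $\lambda\in R^\times$ and $g\in\bG(R)$.
\item The form $h$ vanishes on $\Z^{k+1}$, and it is not divisible by $t_0$ or by any prime.
\item Let $u_i\in S_i/p$. If $p=2$ and $u_3h+u_2\,Sq^2h+u_1\,Sq^4h=0$, then $u_1=u_2=u_3=0$. If $p=3$ and $u_3h+u_1\,\cP^1h=0$, then $u_1=u_3=0$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{tensors}
There are a lattice $E$, a faithful representation of $\bG$ on $E_\Q$, an integral cubic form $\varphi_0$ and integral quadratic forms $\varphi_1,\dots,\varphi_k$ on $E$, with $k\ge4$, such that for every $R$ the group of automorphisms of $E_R$ fixing all the $\varphi_i$ is $\bG(R)$. Moreover $\varphi_1$ is irreducible, and $\varphi_1+\varphi_2$ is irreducible, nondegenerate and not divisible by any prime.
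\end{lemma}

\begin{proof}
Choose $m\ge1$ such that $\bG$ is cut out in $\GL_n$ by polynomials of degree at most $m$ in the matrix entries. Let $D=D_0\oplus\dots\oplus D_m$ be the lattice of integer polynomials of degree at most $m$ on $n\times n$ matrices. It is a commutative ring under multiplication truncated at degree $m$. The group $\GL_n(R)$ acts on the ring $D_R$ by $(gf)(u)=f(ug)$. Let $I\subset D$ be the direct summand of polynomials vanishing on $\bG$. Then $\bG(R)$ preserves $I_R$. Conversely, if $g$ preserves $I_R$, then $f(g)=(gf)(1)=0$ for all $f\in I$, so $g\in\bG(R)$.

Give $M=D\oplus I$ the product $(f,i)(f',i')=(ff',0)$ and the following finite list of operators:
\begin{itemize}
\item the projections onto $D_0,\dots,D_m$ and $I$;
\item the map $(f,i)\mapsto(i,0)$;
\item the maps induced on $D_1$ by left multiplication by the matrix units, extended by zero.
\end{itemize}
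Let $\beta$ be an automorphism of $M_R$ which preserves the product and commutes with these operators. On $D_1$ it commutes with left multiplications, so it is given by some $g\in\GL_n(R)$. Then $\beta=g$ on $D_R$, and $\beta$ is the restriction of $g$ on $I_R$. Hence these automorphisms form the group $\bG(R)$.

Let $E=M\oplus M\oplus M^*\oplus M^*$, with elements $(a,a',\xi,\xi')$, and put
$$
\varphi_0=\xi(a^2),\quad\varphi_1=\xi(a),\quad\varphi_2=\xi'(a'),\quad\varphi_3=\xi(a'),\quad\varphi_4=\xi'(a).
$$
Complete the list with the forms $\xi(Oa)$, for $O$ among the above operators. Each of the four summands of $E$ is the intersection of the radicals of two of $\varphi_1,\dots,\varphi_4$. So an automorphism fixing these four forms preserves the summands, and it is given by some $\beta$ on both copies of $M_R$ and by the contragredient of $\beta$ on both copies of $M_R^*$. It fixes the other forms if and only if $\beta$ commutes with the operators and preserves squares, hence products. The last assertion holds because $M$ has rank at least $2$.
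\end{proof}

\begin{proof}[Proof of Proposition \ref{form}]
With $E$ and $k$ as in Lemma \ref{tensors}, put
$$
q=\sum_{i=0}^kt_i^7,\qquad l=\sum_{i=0}^k(i+1)t_i,\qquad Q=\varphi_1+\varphi_2,\qquad\Phi=t_0^4+t_0\varphi_0+\sum_{i=1}^kt_i^2\varphi_i,
$$
and let $h=q\,l\,Q\,\Phi$. The four factors are $\bG$-invariant and irreducible over $\Q$. For $\Phi$, write $\Phi=\varphi_1t_1^2+\Phi'$ with $\Phi'$ independent of $t_1$. The prime $\varphi_1$ does not divide $\Phi'$, so Eisenstein's criterion applies to the reversed polynomial. Each factor has a coefficient equal to $1$, and $Q$ vanishes on $\Z^{k+1}$. This gives (b).

For (a), let $h\circ\gamma\in\Q h$. The factors have distinct degrees $7,1,2,4$, so $\gamma$ preserves each of them up to a scalar. The directions along which $q$ is constant form $E_\Q$, and those along which $Q$ is constant form $\Q^{k+1}$. So $\gamma$ preserves both summands.

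The Hessian of $q$ on $\Q^{k+1}$ is a multiple of $(t_0\cdots t_k)^5$. Hence $\gamma$ acts on $\Q^{k+1}$ by a monomial matrix. Its nonzero entries have equal seventh powers, so they all equal some $\lambda\in R^\times$. The permutation $\lambda^{-1}\gamma$ of the $t_i$ multiplies $l$ by a scalar. Adding coefficients shows that this scalar is $1$, so the permutation is trivial. Finally, $\lambda^{-1}\gamma$ multiplies $\Phi$ by a scalar, which is $1$ because of the term $t_0^4$. Thus $\lambda^{-1}\gamma$ fixes every $\varphi_i$ and lies in $\bG(R)$. The converse is clear.

For (c), write $h=qh'$. The form $h'$ is nonzero modulo every prime and has degree at most $3$ in each $t_i$ with $i\ge1$. Modulo $2$ we have $Sq^2q=\sum t_j^8$ and $Sq^4q=\sum t_j^9$. By the Cartan formula, the relation in (c) becomes
$$
\sum_{j=0}^kt_j^7\,(a+bt_j+ct_j^2)=0,
$$
where
$$
a=u_3h'+u_2Sq^2h'+u_1Sq^4h',\qquad b=u_2h'+u_1Sq^2h',\qquad c=u_1h'.
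$$
Fix $i\ge1$. The polynomials $a,b,c$ have degree at most $6$ in $t_i$, and so do all the terms with $j\ne i$. The term with $j=i$ is divisible by $t_i^7$, so it vanishes. Taking $i=1,2,3$ and using the Vandermonde determinant gives $a=b=c=0$. Then $u_1$, $u_2$ and $u_3$ vanish in turn.

Modulo $3$ we have $\cP^1q=\sum t_j^9$. The same argument applies with $a=u_3h'+u_1\cP^1h'$, $b=0$ and $c=u_1h'$.
\end{proof}

\section{Realization by finite complexes}

Keep $\Pi$ and $h$ as in Proposition \ref{form}.

\begin{theorem}\label{real}
There is a simply connected finite complex $X$ of dimension $32$, with cells in even dimensions only and with $\pi_2X=\Pi$, such that for every $R$ the action on $\pi_2$ maps $\E(X_R)$ isomorphically onto $\bG(R)\subset\GL(\Pi_R)$.
\end{theorem}

We first build a Postnikov piece over a given ring $R$. Until the proof of the theorem we write $\Pi$ and $S$ for $\Pi_R$ and $S\otimes R$, and cohomology has coefficients in $R$ unless others are shown. Put $V=\Pi^*=S_1$ and $\Sb=S/(h)$. The Koszul differential
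$$
\partial\colon S\otimes\Lambda^jV\to S\otimes\Lambda^{j-1}V,\qquad\partial(v_1\wedge\dots\wedge v_j)=\sum_i(-1)^{i-1}v_i\otimes v_1\wedge\dots\widehat{v_i}\dots\wedge v_j,
$$
is dual, on $\Lambda^jV$, to the product $\Pi\otimes\Lambda^{j-1}\Pi\to\Lambda^j\Pi$. A linear map $\phi$ from $\Lambda^{j-1}V$ to an $S$-module extends $S$-linearly, and we put $\delta\phi=\phi\circ\partial$.

Let $T$ be the standard simplicial abelian group $K(\Pi,1)$, so that $H^*(BT)=S$. It acts by translation on the simplicial $R$-module $J=R[T]\otimes K(\Z,28)$, whose homotopy groups are
$$
\pi_{28+j}J=H_j(T;R)=\Lambda^j\Pi,\qquad j\ge0.
$$
Let $Z=ET\times_TJ$. The augmentation $J\to K(R,28)$ induces a map $Z\to BT\times K(R,28)$, which exhibits the target as $Z[28]$. Define $Y$ to be the homotopy pullback of
$$
BT\xrightarrow{\ (\id,h)\ }BT\times K(R,28)\longleftarrow Z.
$$
The nonzero homotopy groups of $Y$ are $\pi_2Y=\Pi$ and $\pi_{28+j}Y=\Lambda^j\Pi$ for $j\ge1$. The fibre of $Y\to BT$ is the kernel of the augmentation. It is a simplicial abelian group, so its $k$-invariants vanish.

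Put $Y_j=Y[28+j]$, so that $Y_0=BT$. We regard the $k$-invariants of $Y$ as linear maps
$$
\kappa_j\colon\Lambda^jV\longrightarrow H^{29+j}(Y_{j-1}).
$$

\begin{lemma}\label{kinv}
\begin{enumerate}[{\rm (a)}]
\item The Whitehead product $\pi_2Y\otimes\pi_{28+j}Y\to\pi_{29+j}Y$ is the exterior product, up to sign.
\item $\kappa_1(v)=\pm vh$.
\item Let $j\ge2$, let $f\colon X'\to Y_{j-1}$ be a map and let $\phi\colon\Lambda^{j-1}V\to H^{27+j}(X')$ be linear. Then
$$
(\phi\cdot f)^*\kappa_j=f^*\kappa_j\pm\delta\phi,
$$
where $H^*(X')$ is an $S$-module through $f$.
\item If $\gamma\in\GL(\Pi)$ and $h\circ\gamma=ch$ with $c\in R^\times$, there is a self equivalence $f_\gamma$ of $Y_2$ which induces $\gamma$ on $\pi_2$ and satisfies $f_\gamma^*\kappa_3(\omega)=c\,\kappa_3(\gamma^*\omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute Whitehead products in $Z$, using the zero section and \S\ref{principal}. For $x\colon S^1\to T$ and $\alpha\colon S^i\to J$, the difference class is represented by $(\theta,u)\mapsto(x(\theta)-1)\,\alpha(u)$. This is the Pontryagin product in $H_*(T;R)=\Lambda\Pi$. As $Y\to Z$ is an isomorphism on $\pi_2$ and on $\pi_i$ for $i>28$, we get (a). Then (c) is Lemma \ref{cross}.

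The $k$-invariant of $Z[29]$ vanishes on $BT$, because of the zero section. By Lemma \ref{cross} it is therefore $v\mapsto\pm v\times\iota$, where $\iota$ is the fundamental class of $K(R,28)$. Pulling back along $(\id,h)$ gives (b).

For (d), let $\gamma$ act on $T$, $ET$ and $J$, and multiply $J$ by $c$. This gives a self equivalence of $Z$ covering $\gamma\times c$. Since $(\gamma\times c)\circ(\id,h)\simeq(\id,h)\circ\gamma$, it induces a self equivalence of $Y$. The latter acts by $\gamma$ on $\pi_2$ and by $c\,\Lambda^j\gamma$ on $\pi_{28+j}$. Now (d) is the naturality of $k$-invariants.
\end{proof}

We now modify the third $k$-invariant. Let $e_0,\dots,e_k$ be the standard basis of the first summand of $\Pi$.

\begin{definition}
Let $W=t_0\wedge\Lambda^2V$, a direct summand of $\Lambda^3V$, and define
$$
\tau\colon W\longrightarrow S_{16}=H^{32}(BT),\qquad\tau(\omega)=\langle\omega,e_0\wedge e_1\wedge e_2\rangle\,t_3^{16}.
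$$
Let $\varpi\colon P\to Y_2$ be the principal fibration with fibre $K(W^*,31)$ and $k$-invariant
$$
\kappa=\kappa_3|_W+\tau\colon W\longrightarrow H^{32}(Y_2).
$$
\end{definition}

The group $\bG(R)$ fixes the $e_i$ and the $t_i$. So it preserves $W$, and $\tau$ is equivariant. The construction is natural in $R$, and the space $P$ built over $R$ is the $R$-localization of the one built over $\Z$.

Both $\kappa_3$ and $\tau$ vanish on the fibre of $Y_2\to BT$. Hence the fibre of $P\to BT$ is
$$
F\simeq K(\Pi,29)\times K(\Lambda^2\Pi,30)\times K(W^*,31).
$$
Denote its fundamental classes by $y\colon V\to H^{29}(F)$, $z\colon\Lambda^2V\to H^{30}(F)$ and $w\colon W\to H^{31}(F)$. As $\tau$ comes from $BT$, Lemma \ref{cross} shows that the Whitehead product $\pi_2P\otimes\pi_{30}P\to\pi_{31}P$ is, up to sign, the exterior product followed by $\Lambda^3\Pi\to W^*$.

With coefficients in $R$ or $\F_p$, the classes of $F$ in degrees $29$ and $30$ are detected on spheres. So (\ref{wang}) and Lemma \ref{kinv} give, in the Serre spectral sequence of $P\to BT$,
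\begin{equation}\label{diff}
d_2z=\pm(1\otimes y)\partial,\qquad d_2w=\pm(1\otimes z)\partial,\qquad y(v)\text{ transgresses to }\pm vh.
\end{equation}

We record two properties of $\partial$, valid also modulo any prime. First, multiplication $S\otimes V\to S$ identifies the cokernel of $\partial\colon S\otimes\Lambda^2V\to S\otimes V$ with $\bigoplus_{i\ge1}S_i$, and $\partial$ is injective on $\Lambda^2V$. Second, $\partial$ is injective on $S\otimes W$. Indeed, let $V'$ be a complement of $t_0$ in $V$. For $\omega\in\Lambda^2V'$, the component of $\partial(t_0\wedge\omega)$ in $S\otimes\Lambda^2V'$ is $t_0\otimes\omega$.

\begin{proposition}\label{gap}
Let $R=\Z$. Then $H^j(P;\F_p)=0$ for every prime $p$ and every odd $j\le33$.
\end{proposition}

\begin{proof}
In positive degrees up to $33$, the cohomology $H^*(F;\F_p)$ is the direct sum of the following copies of $V/p$, $\Lambda^2V/p$ and $W/p$:
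$$
\begin{array}{c|ccccc}
\text{degree}&29&30&31&32&33\\ \hline
p=2&y&z&w,\ Sq^2y&Sq^3y,\ Sq^2z&Sq^4y,\ Sq^3z,\ Sq^2w\\
p=3&y&z&w&0&\cP^1y\\
p\ge5&y&z&w&0&0
\end{array}
$$
The differential $d_2$ is $S$-linear and is given on all these classes by (\ref{diff}) and (\ref{wang}). It is injective on $S\otimes w$ and on the sum of the copies $Sq^3z$ and $Sq^2w$. It vanishes on $y$ and on its Steenrod operations. Its images in $S\otimes y$ and in $S\otimes Sq^2y$ are the Koszul boundaries.

The base has cohomology in even degrees only. So the terms of $E_3$ of odd total degree at most $33$ are
$$
\begin{array}{lll}
E_3^{2i,29}\cong S_{i+1}/p&\text{for }i=0,1,2,&\theta=1,\\
E_3^{2i,31}\cong S_{i+1}/p&\text{for }i=0,1\text{ and }p=2,&\theta=Sq^2,\\
E_3^{0,33}\cong S_1/p&\text{for }p=2,3,&\theta=Sq^4\text{ or }\cP^1.
\end{array}
$$
In each line the class of $s\otimes\theta y(v)$ corresponds to $sv$.

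The class $\theta y(v)$ transgresses to $\pm\theta(vh)$. Hence $s\otimes\theta y(v)$ is a cycle until it reaches the bottom row, where its differential is $\pm s\,\theta(vh)$. At that stage the bottom row has been divided, in the relevant degree, by the images of the earlier lines and by nothing else. We have
$$
Sq^2(vh)=vSq^2h+v^2h,\qquad Sq^4(vh)=vSq^4h+v^2Sq^2h,\qquad\cP^1(vh)=v\cP^1h+v^3h.
$$
So, modulo the images of the earlier lines, the differential is the map $u\mapsto\pm u\,\theta(h)$ on $S_{i+1}/p$. It is injective by Proposition \ref{form}(b) and (c); in total degree below $33$, multiply a relation by a power of $t_0$ before applying (c). Thus nothing survives in odd total degree at most $33$.
\end{proof}

\begin{lemma}\label{coh}
For every $R$ we have $H^{29}(P)=H^{31}(P)=0$, $H^{28}(P)=S_{14}$ and $H^{30}(P)=\Sb_{15}$. The map $S_{16}\to H^{32}(P)$ induces an injection $\Sb_{16}\to H^{32}(P)$.
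\end{lemma}

\begin{proof}
By Proposition \ref{gap}, the integral homology of the space built over $\Z$ is zero in odd degrees up to $33$ and free in even degrees up to $32$. This gives the vanishing. With coefficients in $R$, the cohomology of $F$ in degrees $29,30,31$ is $V$, $\Lambda^2V$, $W$. The differential $d_2$ is injective on the last two. So in degrees up to $32$ the bottom row is hit only by $S\otimes y$, whose image consists of the multiples $uh$ with $u$ of positive degree. The other assertions follow.
\end{proof}

\begin{proposition}\label{autP}
The action on $\pi_2$ maps $\E(P)$ isomorphically onto $\bG(R)$.
\end{proposition}

\begin{proof}
Let $g\in\bG(R)$. By Lemma \ref{kinv}(d) and the equivariance of $\tau$, we have $f_g^*\kappa(\omega)=\kappa(g^*\omega)$ for $\omega\in W$. So $f_g$ lifts to a self equivalence of $P$ inducing $g$ on $\pi_2$.

Now let $f$ be any self equivalence of $P$, and let $\gamma=\pi_2(f)$. Then $\gamma^*$ preserves the kernel $Vh$ of $S_{15}\to H^{30}(P)$. Taking greatest common divisors gives $h\circ\gamma\in\Q h$. By Proposition \ref{form}(a), $\gamma=\lambda g$ with $\lambda\in R^\times$ and $g\in\bG(R)$. After composing with a lift of $g^{-1}$ we may assume $\gamma=\lambda$. It remains to prove that $\lambda=1$ and $f\simeq\id$.

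Let $f_\lambda$ be given by Lemma \ref{kinv}(d), with $c=\lambda^{14}$ and $f_1=\id$. The maps $\varpi f$ and $f_\lambda\varpi$ from $P$ to $Y_2$ have homotopic projections to $BT$. Their projections to $Y_1$ are then homotopic too, since $H^{29}(P)=0$. So
$$
\varpi f\simeq\phi\cdot(f_\lambda\varpi)\quad\text{for some}\quad\phi\colon\Lambda^2V\to H^{30}(P)=\Sb_{15}.
$$
We pull $\kappa$ back along both sides. We have
$$
f_\lambda^*\kappa_3=\lambda^{17}\kappa_3,\qquad f_\lambda^*\tau=\lambda^{16}\tau,\qquad\varpi^*\kappa=0,
$$
and the action of $\phi$ does not change $\tau$. Lemma \ref{kinv}(c) therefore gives
$$
0=(\lambda^{16}-\lambda^{17})\,\tau\pm\lambda\,\delta\phi|_W .
$$
By Lemma \ref{coh} this is an equality of maps $W\to\Sb_{16}$. Apply it to $t_0\wedge t_1\wedge t_2$ and evaluate the resulting polynomial at $e_3$. This is legitimate because $h(e_3)=0$. The term $\delta\phi(t_0\wedge t_1\wedge t_2)$ lies in the ideal $(t_0,t_1,t_2)$ and contributes zero, while $\tau$ contributes $1$. Hence $\lambda=1$ and $\delta\phi|_W=0$.

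For $\omega\in\Lambda^3V$ we now have
$$
0=\delta\delta\phi(t_0\wedge\omega)=t_0\,\delta\phi(\omega)-\delta\phi(t_0\wedge\partial\omega)=t_0\,\delta\phi(\omega).
$$
As $t_0$ is not a zero divisor in $\Sb$, it follows that $\delta\phi=0$. Let $d$ be the rank of $V$, so that $d\ge4$. The Koszul complex $\Hom(\Lambda V,S)$ has cohomology only in degree $d$. By the exact sequence $0\to S\xrightarrow{h}S\to\Sb\to0$, the complex $\Hom(\Lambda V,\Sb)$ is exact in degree $2$. So $\phi=\delta a$ for some $a\colon V\to S_{14}=H^{28}(P)$.

Let the class $[S^1]\times a$ act on the composite $S^1\times P\to P\to Y_1$. This produces a loop in $\map(P,Y_1)$. By Lemma \ref{kinv}(c), $\kappa_2$ sends this loop to $\pm\delta a$. By \S\ref{principal}, $\phi$ stabilizes the class of $\varpi$, that is, $\varpi f\simeq\varpi$. Finally $H^{31}(P)=0$, so $f\simeq\id$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
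Let $P$ be built over $\Z$. By Proposition \ref{gap} and \cite[Proposition 4C.1]{hat}, it has a cell structure of finite type with no cells of odd dimension at most $33$. Let $X$ be the $32$-skeleton, which is also the $33$-skeleton. It has cells of dimension $32$, since $\Sb_{16}\ne0$.

The map $X_R\to P_R$ is $33$-connected and $\dim X=32$, so $[X,X_R]\to[X,P_R]$ is bijective. The pair $(P,X)$ has cells in dimensions at least $34$, and $\pi_jP_R=0$ for $j\ge32$. So $[P,P_R]\to[X,P_R]$ is bijective too. Thus passing to the $31$st Postnikov section is an isomorphism of monoids $[X_R,X_R]\cong[P_R,P_R]$. Apply Proposition \ref{autP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prin1}]
As $X$ is simply connected, $\E(X)=\E^A(X)$ when $A$ is a point, so (i) implies (ii). Theorem \ref{nec} shows that (ii) implies (iv), and Theorem \ref{real} that (iv) implies (i). Clearly (iv) implies (iii), and the converse is Lemma \ref{cong}.
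\end{proof}

\section{Some examples}

Call a group {\em realizable} if it satisfies the conditions of Theorem \ref{prin1}.

\begin{ex}[Classical groups]
Condition (iv) holds for all finite groups, for $\GL_n(\Z)$, $\SL_n(\Z)$ and $\mathrm{Sp}_{2g}(\Z)$, and for the orthogonal group of any integral quadratic form. By the congruence subgroup theorem \cite{bms}, all subgroups of finite index in $\SL_n(\Z)$, $n\ge3$, and in $\mathrm{Sp}_{2g}(\Z)$, $g\ge2$, are realizable as well.
\end{ex}

\begin{ex}[Nilpotent groups]
Let $\Gamma$ be finitely generated and nilpotent. Its rationalization is $\bG(\Q)$ for a unipotent group $\bG$. Lemma \ref{cong} applies to $\Gamma\to\bG(\Q)$, with $\Gamma'$ any torsion free normal subgroup of finite index. So $\Gamma$ is realizable.

If $\bG$ is unipotent and $X$ is the complex of Theorem \ref{real}, the spectral sequence of \S4 shows that the whole of $\E(X)$ acts nilpotently on $H_*(X)$. The Lie model of \cite{ffm1,ffm2} then describes the full classifying space $B\aut(X_\Q)$, and its homology in degree zero is the Lie algebra of $\bG$. Hence every finite dimensional nilpotent Lie algebra over $\Q$ arises in this way.
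\end{ex}

We end with free groups. The level $m$ principal congruence subgroup of $\SL_2(\Z)$ is free for $m\ge3$, of rank $1+|\SL_2(\Z/m)|/12$. The matrices $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ generate a free group of rank $2$ which contains the subgroup of level $4$. All these groups are realizable. The rest of Theorem \ref{prin3} follows from:

\begin{theorem}\label{free}
Let $\ell>2000$ be a prime such that none of the numbers $c\ell-1$, with $c$ dividing $768$, is prime. Then the free group of rank $\ell+1$ is not realizable. There are infinitely many such primes $\ell$.
\end{theorem}

\begin{lemma}\label{sl2}
A realizable nonabelian free group $\Gamma$ is isomorphic to an arithmetic subgroup of $\PGL_2(\Q)$ which contains the image of a principal congruence subgroup of $\SL_2(\Z)$.
\end{lemma}

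\begin{proof}
Write $\Gamma=\bH(\Z)$, where we may take $\Gamma$ Zariski dense in $\bH$. The group $\Gamma^0=\Gamma\cap\bH^0$ is free and nonabelian. So it has no nontrivial solvable normal subgroup, and no two nontrivial normal subgroups of it commute. In particular the unipotent radical of $\bH$ is trivial. Then $\bH^0$ is an almost direct product of a torus and almost $\Q$-simple groups.

Isogenies preserve arithmetic subgroups \cite{bor}, so the intersections of $\Gamma$ with these factors generate a subgroup of finite index in $\Gamma^0$. By density, each nontrivial factor meets $\Gamma$ nontrivially. Hence $\bH^0$ is almost $\Q$-simple.

Let $d$ be the dimension of the symmetric space of $\bH^0(\mathbb R)$ and let $r$ be the $\Q$-rank. By Borel and Serre \cite{bs}, $d-r$ is the cohomological dimension of $\Gamma^0$, which is $1$. Since $d\ge2r$ and $d\ne1$, we get $r=1$ and $d=2$. An isotropic almost $\Q$-simple group has no compact real factor. So the Lie algebra of $\bH$ is an isotropic form of $\mathfrak{sl}_2$, that is, $\mathfrak{sl}_2(\Q)$.

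The adjoint representation $\bH\to\PGL_2$ has finite kernel, so it is injective on $\Gamma$, and the image is arithmetic. The projection $\SL_2\to\PGL_2$ factors through $\bH$, and the preimage of $\Gamma$ in $\SL_2(\Q)$ is open.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Suppose that $\Gamma\subset\PGL_2(\Q)$ is as in Lemma \ref{sl2} and has rank $\ell+1$. We use Helling's theorem \cite{hel}. After conjugation in $\PGL_2(\Q)$, the elements of $\Gamma$ of positive determinant lie in the Atkin--Lehner extension of $\Gamma_0(N)\subset\PSL_2(\Z)$, for some squarefree $N$. If $N$ has $\nu$ prime factors, $\Gamma_0(N)$ is normal of index $2^\nu$ in this extension.

So $\Delta=\Gamma\cap\Gamma_0(N)$ has index $2^a$ in $\Gamma$, with $a\le\nu+1$, and it is a congruence subgroup of $\PSL_2(\Z)$. The Euler characteristics of $\Gamma$ and $\PSL_2(\Z)$ are $-\ell$ and $-1/6$. Hence the index of $\Delta$ in $\PSL_2(\Z)$ is
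$$
i=6\cdot2^a\ell .
$$
This is divisible by the index $\prod_{p\mid N}(p+1)$ of $\Gamma_0(N)$. At most one of the factors $p+1$ is divisible by $\ell$. The product of the others divides $3\cdot2^{\nu+2}$ and is at least $3\cdot4^{\nu-2}$. Thus $\nu\le6$, and $i$ divides $768\,\ell$.

The group $\Delta$ corresponds to a subgroup $D$ of index $i$ in some $\SL_2(\Z/m)=\prod_pG_p$, where $G_p=\SL_2(\Z/p^{m_p})$. Put $i_p=[G_p:G_p\cap D]$. Each $i_p$ divides $i$ because $G_p$ is normal, and $i$ divides $\prod_pi_p$. So $\ell$ divides $i_p$ for some $p$. As $\ell$ then divides $p(p^2-1)$, we have $p\ge\ell-1$.

For $p\ge5$, a proper subgroup of $G_p$ has proper image in $\SL_2(\F_p)$ \cite[IV.3.4]{ser1}. We obtain a proper subgroup $D'\subset\SL_2(\F_p)$ whose index divides $768\,\ell$. By Dickson's classification \cite[\S2]{ser2}, either $D'$ lies in a Borel subgroup, or its order is prime to $p$ and at most $\max(2(p+1),120)$.

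In the second case $p$ divides the index, so $p=\ell$ and $|D'|\ge(p^2-1)/768$. This is impossible for $p>2000$. In the first case $p+1$ divides $768\,\ell$. Since $p+1>768$, we get $p=c\ell-1$ with $c$ dividing $768$, contrary to the hypothesis.

Finally, choose distinct primes $q_c>768$, one for each divisor $c$ of $768$. By Dirichlet's theorem there are infinitely many primes $\ell$ with $c\ell\equiv1\bmod q_c$ for all $c$. All sufficiently large ones satisfy the hypothesis.
\end{proof}

\end{document}
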